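\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{qst}{\bf Question}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\PP{\mathbb P}\def\LL{\mathbb L}\def\Qb{\bar{\mathbb Q}}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cM{\mathcal M}\def\cT{\mathcal T}\def\fm{\mathfrak m}
\def\Pan{\PP^{1,\mathrm{an}}_{\LL}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lyap}{Lyap}\DeclareMathOperator{\NA}{NA}
\DeclareMathOperator{\Dev}{Dev}

\begin{document}

\title[Degeneration of dynamical Mahler measures]{Degeneration of dynamical Mahler measures and heights of subvarieties in families}
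\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take finitely many algebraic families of rational maps, defined over a number field and degenerating at $t=0$, and integrate the logarithm of a polynomial against the product of their equilibrium measures. We show that at each place this integral is an affine function of $\log|t|^{-1}$, up to an error bounded by a negative power of $\log|t|^{-1}$. This applies to the Lyapunov exponent, for which such a bound is optimal. We deduce that Tate's theorem on the variation of the canonical height holds for subvarieties of any dimension in split systems on $(\PP^1)^k$. In particular, the Arakelov--Zhang pairing of two families is a Weil height on the parameter curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper is about what remains of a degenerating dynamical integral once its non-Archimedean part has been removed. For a meromorphic family $f_t$ of endomorphisms of $\PP^k_\C$, C.~Favre~\cite{Fa} proved that the equilibrium measures converge in the hybrid space. He deduced that the Lyapunov exponent grows like $\log|t|^{-1}$ times the exponent of the induced $t$-adic map, and he asked how regular the error term is \cite[Problem~1]{Fa}. This term may be unbounded when the coefficients are transcendental, as L.~DeMarco and Y.~Okuyama showed~\cite{DO}. Favre recorded the expectation that it is continuous for algebraic families of rational maps over number fields.

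The global form of the problem goes back to G.~Call and J.~Silverman~\cite{CS}, who asked whether canonical heights in a one-parameter family are Weil heights on the base. Both questions make sense for subvarieties as well as for points. We answer them for subvarieties of every dimension in arbitrary products of one-dimensional systems, with a rate of convergence.

Let $K$ be a number field. Let $F_1,\dots,F_r$ be homogeneous lifts of rational maps $f_i$ of degrees $d_i\ge2$. Let $P(Z_1,\dots,Z_r)$ be a non-zero polynomial, homogeneous of degree $n_i$ in the pair of variables $Z_i$. We assume that all coefficients belong to $K((t))$ and are algebraic over $K(t)$. Given a place $v$ of $K$ and a small $t\in\C_v^*$, write $G_{i,t}=\lim_N d_i^{-N}\log\|F_{i,t}^N\|_v$, and let $\mu_{i,t}$ be the equilibrium measure of $f_{i,t}$. The \emph{dynamical Mahler measure} of $P$ is
\[
M_v(t)=\int\Big(\log|P_t(Z_1,\dots,Z_r)|_v-\sum_i n_i\,G_{i,t}(Z_i)\Big)\,d\mu_{1,t}\cdots d\mu_{r,t}~.
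\]
The same formula for the $t$-adic norm, normalized by $|t|=e^{-1}$, defines a real number $M_{\NA}$.

\begin{Theorem}\label{thm:local}
There exist $\epsilon>0$ and real numbers $\beta_v$ such that, at every place $v$,
\begin{equation}\label{eq:A1}
M_v(t)=M_{\NA}\,\log|t|_v^{-1}+\beta_v+O\big((\log|t|_v^{-1})^{-\epsilon}\big)\quad\text{as }t\to0~.
\end{equation}
Moreover there are numbers $c_v\ge0$, almost all equal to zero, such that
\begin{equation}\label{eq:A2}
\sum_v\ \sup_{0<|t|_v<e^{-c_v}}\big|M_v(t)-M_{\NA}\,\log|t|_v^{-1}\big|<\infty~.
\end{equation}
\end{Theorem}

No assumption is made on the limiting non-Archimedean dynamics. For $r=1$ and $P=\det DF_1$ we obtain the following answer to Favre's question.

\begin{Theorem}\label{thm:lyap}
Let $f_t$ be a family of rational maps as above, and fix an embedding $K\subset\C$. Let $f_{\NA}$ be the induced $t$-adic map. Then for some $\beta\in\R$ and $\epsilon>0$ we have
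\[
\Lyap(f_t)=\Lyap(f_{\NA})\,\log|t|^{-1}+\beta+O\big((\log|t|^{-1})^{-\epsilon}\big)~.
\]
For $f_t(z)=tz^d+z^{d-1}+2$ with $d\ge3$ and $t>0$, the remainder has exact order $(\log t^{-1})^{-\kappa_d}$, where $\kappa_d=\frac{\log d}{\log(d-1)}-1$.
\end{Theorem}

Thus the error term is not H\"older continuous in general, and $\epsilon$ cannot be chosen independently of the degree.

We turn to heights. A split endomorphism $f=(f_1,\dots,f_k)$ of $(\PP^1)^k$ over $\Qb$, with $\deg f_i\ge2$, determines canonical adelic line bundles $\bar L_1,\dots,\bar L_k$, see~\cite{Zh}. The canonical height of a cycle $Y$ of dimension $m$ is $\hat h_f(Y)=(\bar L_1+\dots+\bar L_k)^{m+1}\cdot Y$. The same definition applies over a function field.

\begin{Theorem}\label{thm:tate}
Let $B$ be a smooth projective curve over $\Qb$. Let $f$ be a split endomorphism of $(\PP^1)^k$ as above and let $Y\subset(\PP^1)^k$ be any subvariety, both defined over $\Qb(B)$. There exists an $\R$-divisor $\mathsf D$ on $B$, of degree $\hat h_f(Y)$, such that
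\[
\hat h_{f_x}(Y_x)=h_{\mathsf D}(x)+O(1)
\]
for $x$ outside a finite subset of $B(\Qb)$.
\end{Theorem}

The height of the diagonal of $(\PP^1)^2$ is twice the Arakelov--Zhang pairing $\langle f_1,f_2\rangle$ of~\cite{PST}. Hence $x\mapsto\langle f_{1,x},f_{2,x}\rangle$ is a Weil height for any two families.

\smallskip

For points, Theorem~\ref{thm:tate} is modelled on Tate's theorem for elliptic surfaces~\cite{Ta}. It was proved by Ingram for polynomials~\cite{In}. Continuity of the local error term for polynomials is due to Favre and Gauthier~\cite{FG}, following Ghioca and Ye~\cite{GY}. The work closest to ours is that of DeMarco and Mavraki~\cite{DM}. They obtained continuity and Tate's estimate for a point that lies in the non-Archimedean Fatou set at every place of the function field. As they point out, infinitely many terms of~\eqref{eq:A2} may be non-zero.

For subvarieties of positive dimension in polarized systems, Gauthier and Vigny~\cite{GV} obtained an error $o(h(x))$. Degenerations of the local Arakelov--Zhang pairing were studied by DeMarco, Krieger and Ye~\cite{DKY} and by Poineau~\cite{Po}.

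\smallskip

Let us describe the proof. As in~\cite{Fa}, we write $M_v$ as a telescoping sum. Its terms are averages of functions $d^{-N}\psi\circ f^N$, where $\psi$ is a fixed model function on the Berkovich line. The Laplacian of $\psi\circ f^\ell$ has mass of order $d^\ell$, so the product formula alone shows no decay of these terms.

Our main observation concerns maps without potential good reduction. For such a map, $\psi\circ f^\ell$ has a \emph{majorant} that touches it at any prescribed point and whose Laplacian has mass $O(\delta^\ell)$ with $\delta<d$ (Proposition~\ref{prop:majorant}). We apply the product formula to this majorant. Its arithmetic complexity is exponential in $\ell$, so we use it only for a small proportion of the $N$ iterates. The same estimate shows that iterated preimages in the other factors converge on discs that are not too small. This is what allows us to pass from points to subvarieties.

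Gaining an exponential factor from non-maximal local degrees is a classical device in equidistribution theory. Combining Jensen's formula with the product formula is familiar from the theory of $G$-functions.

\smallskip

Two parts of Favre's problem are not settled here. We do not treat general endomorphisms of $\PP^k$ with $k\ge2$. Nor do we decide whether $M_{\NA}$ is rational; Li and Luo~\cite{LiLuo} recently constructed a meromorphic family, expected not to be algebraic, for which $\Lyap(f_{\NA})$ is transcendental. We return to both points in \S\ref{sec:questions}.

\medskip

\noindent{\bf Notation}.
Sums over places carry the weights $[K_v:\Q_v]/[K:\Q]$. They are therefore unchanged when $K$ is enlarged, which we do freely. We put $\varepsilon_v=1$ if $v$ is Archimedean and $\varepsilon_v=0$ otherwise. An \emph{adelic constant} is a family $\sigma=(\sigma_v)$ of non-negative numbers, almost all zero, and we set $|\sigma|=\sum_v\sigma_v$. For $t\in\C_v^*$ we always write $s=\log|t|_v^{-1}$.

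The norm $\|\cdot\|$ of a vector or of a polynomial is the largest absolute value of its coefficients. We let $\LL$ be the completed field of Puiseux series over $\Qb$, with $|t|_\LL=e^{-1}$, and $\cA\subset\LL$ the algebraic closure of $\Q(t)$. The letter $C$ denotes constants that depend only on the fixed data and may change from line to line.

\section{Model functions and bad reduction}\label{sec:model}

In this section we work on the Berkovich line $\Pan$ and construct the majorants mentioned above. We refer to~\cite{BR} for background.

\subsection{The general setup}\label{sec:setup}
In \S\S\ref{sec:model}--\ref{sec:radius}, $f$ is a rational map of degree $d\ge2$. It has a lift $F$ with coefficients in $\cA\cap K((t))$ and $\|F\|_\LL=1$. We assume that the zeroes, poles and critical points of $f$ are defined over $K((t))$. This can be arranged by enlarging $K$ and replacing $t$ by one of its roots. We call $f$ \emph{good} if $|\Res F|_\LL=1$, and \emph{bad} if it is not conjugate over $\LL$ to a good map.

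Suppose $f$ is bad. We use the following facts from~\cite{FRL}. The equilibrium measure $\mu$ of $f$ is not a Dirac mass. The exceptional set consists of at most two superattracting periodic points. For every non-exceptional $x\in\Pan$, the measures $d^{-j}(f^j)^*\delta_x$ converge to $\mu$.

A \emph{trap} is a union $\cT$ of disjoint open discs, one around each exceptional point and contained in its residue class, such that $f(\cT)\subset\cT$. There are arbitrarily small traps. When $f$ has no exceptional point, the trap is empty.

\begin{lemma}\label{lem:split}
Let $f$ be bad and let $\cT$ be a trap.
\begin{enumerate}
\item There exists $k\ge1$ such that $\deg_x(f^k)\le d^k-1$ whenever $f^k(x)\notin\cT$.
\item There exists $\delta<d$ such that for all $N$ and all $b\in\Qb\setminus\cT$, every $y\in f^{-N}(b)$ has ramification index at most $C\delta^N$ over $\Qb((t))$.
\end{enumerate}
\end{lemma}

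\begin{proof}
Choose disjoint open discs $W_1,W_2$ that meet the support of $\mu$. By equidistribution, the open sets $f^j(W_1)\cap f^j(W_2)$ cover the compact set $\Pan\setminus\cT$. Those with $j\le k$ suffice, for some $k$. Thus for each $x\notin\cT$ there is $j\le k$ such that $f^{-j}(x)$ meets both discs. In particular $f^{-k}(x)$ has at least two elements, which gives (1).

Let $\Lambda$ be a finite extension of $\Qb((t))$ whose absolute Galois group preserves $W_1$. Let $x\notin\cT$ be algebraic over $\Lambda$. The absolute Galois group of $\Lambda(x)$ is not transitive on $f^{-j}(x)$, so it is not transitive on $f^{-k}(x)$. Hence every point of $f^{-k}(x)$ has degree at most $d^k-1$ over $\Lambda(x)$. No preimage of $b$ lies in $\cT$, and (2) follows by induction.
\end{proof}

\subsection{Model functions}
A \emph{model function} is a function on $\Pan$ of the form
\begin{equation}\label{eq:model}
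u(z)=u(\infty)+\sum_i m_i\log\max\{|z-y_i|,e^{-\rho_i}\}~,
\end{equation}
with $y_i\in\cA$, $\rho_i\in\R$, $m_i\in\Z\setminus\{0\}$ and $\sum m_i=0$. We take the points $\zeta_i=\zeta(y_i,e^{-\rho_i})$ to be distinct. Equivalently, $u$ factors through the retraction onto a finite tree with vertices of type 2 or 3, and is piecewise affine there with integer slopes.

Model functions are stable under sums, maxima, minima and composition with $f$. Their rational multiples are dense among continuous functions. The Laplacian of $u$ is $\Delta u=\sum m_i\delta_{\zeta_i}$, and $\Delta(u\circ f)=f^*\Delta u$.

We write $\|u\|=\frac12\sum|m_i|$ for the common mass of $(\Delta u)^+$ and $(\Delta u)^-$. Comparing outgoing slopes at each point, we get
\begin{equation}\label{eq:max}
(\Delta\max\{u,u'\})^-\le(\Delta u)^-+(\Delta u')^-~.
\end{equation}
Hence $\|\cdot\|$ is subadditive under maxima and under minima.

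Let $S\subset\PP^1(\cA)$ be a finite set containing $\infty$, and let $R\ge1$. We say that $u$ has \emph{type} $(S,R)$ if it is constant on each open disc disjoint from $S$ and on each open chordal ball of radius $e^{-R}$. No $\zeta_i$ lies in such a disc or ball, so in~\eqref{eq:model} we may then take
\begin{equation}\label{eq:type}
y_i\in S,\qquad |y_i|_\LL\le e^R,\qquad|\rho_i|\le R~.
\end{equation}
The map $f$ is Lipschitz for the chordal metric, and it sends a disc disjoint from $f^{-1}(S)$ onto a disc disjoint from $S$. Therefore $u\circ f$ has type $(f^{-1}(S)\cup\{\infty\},R+C)$.

We shall use the model functions
\begin{align*}
\psi_F(z)&=\log\|F(z,1)\|-d\log^+|z|~,\\
\psi_b(z)&=\log\max\{|z-b|,e^{-1}\}-\log\max\{|z-b|,1\}~.
\end{align*}
Let $\cF$ consist of $\pm\psi_F$ and of the functions $\pm\psi_b$, where $b$ ranges over the roots of unity that are not the reduction of an exceptional point.

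\subsection{Majorants with small Laplacian}

\begin{proposition}\label{prop:majorant}
Suppose $f$ is bad. There exist $\delta\in(1,d)$, $C>0$ and a finite set $S_0\subset\PP^1(\cA)$ with the following property. For all $\psi\in\cF$, all $\ell\ge1$ and all $p_1,\dots,p_n\in\Pan$, there is a model function $u$ such that
\[
u\ge\psi\circ f^\ell,\qquad u(p_j)=\psi(f^\ell(p_j))\ \text{ for all } j,\qquad\|u\|\le Cn\,\delta^\ell~.
\]
It has type $(S_\ell,C\ell)$, where $S_\ell=\bigcup_{j\le\ell}f^{-j}(S_0\cup\{b\})$. Here $b$ is omitted if $\psi=\pm\psi_F$.
\end{proposition}

\begin{proof}
Taking a minimum, we may assume that there is only one point $p$. Fix $A$ such that $|\psi|\le A$ for all $\psi\in\cF$. Choose a trap $\cT'$ so small that every $\psi\in\cF$ is constant on each of its discs, and a trap $\cT$ whose closure lies in $\cT'$. Let $k$ be given by Lemma~\ref{lem:split} for $\cT$, and put $g=f^k$.

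Call \emph{cut-off} for an open set $V$ any model function $\chi$ with values in $[-A,A]$ that equals $A$ outside a compact subset of $V$. By density, we can make $\chi$ equal to $-A$ near any given compact subset of $V$. We fix finitely many cut-offs, of two kinds.

First, for each disc $D$ of $\cT$, let $D'$ be the disc of $\cT'$ containing it. Choose a cut-off $\chi_D$ for $D'$ that equals $-A$ on $D$.

Next, each point of the compact set $g^{-1}(\Pan\setminus\cT)$ has a neighborhood $V$ in which $g$ takes every value at most $d^k-1$ times, counted with multiplicity. Choose finitely many such sets $V$, with cut-offs $\chi_V$, so that the sets $\{\chi_V=-A\}$ cover this compact set.

Let $S_0$ contain $0$, $\infty$ and the zeroes and poles of $f$. Take it large enough that all these cut-offs have type $(S_0,C)$.

We now construct $u$, with values in $[-A,A]$, by induction on $\ell\ge0$. For $\ell<k$ we take $u=\psi\circ f^\ell$. Let $\ell\ge k$.

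If $g(p)$ lies in a disc $D$ of $\cT$, then $\psi\circ f^{\ell-k}$ is equal to a constant $a$ on $D'$. The function $u=\max\{a,\chi_D\}\circ g$ is a majorant with the right value at $p$, and $\|u\|\le C$.

Otherwise $\chi_V(p)=-A$ for some $V$. Let $u'$ be the function already constructed for $\ell-k$ and the point $g(p)$, and put
\[
u=\max\{u'\circ g,\chi_V\}~.
\]
Then $u\ge\psi\circ f^\ell$, with equality at $p$. Since $u=A$ outside a compact subset of $V$, the measure $\Delta u$ is supported in $V$. By~\eqref{eq:max},
\[
\|u\|\le\big(g^*(\Delta u')^-\big)(V)+\|\chi_V\|\le(d^k-1)\,\|u'\|+C~.
\]
This proves the bound on $\|u\|$ with $\delta^k=d^k-\frac12$. The assertion on the type is clear from the construction.
\end{proof}

\section{Specialization of model functions}

Our aim is now to compare $\psi\circ f^\ell$ with its specializations at all places of $K$ simultaneously. We write $\tau=t^{1/q}$, where $q$ is a common denominator for the Puiseux series under consideration. The \emph{specialization} of the expression~\eqref{eq:model} at $\tau\in\C_v^*$ is the continuous function on $\PP^1(\C_v)$ given by
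\[
u_\tau(z)=u(\infty)\,s+\sum_i m_i\log\max\{|z-y_i(\tau)|_v,|t|_v^{\rho_i}\}~.
\]

\subsection{A transfer principle}
Let $H\ge2$. We say that $y\in\cA$ has \emph{complexity} at most $H$ if it is a root of a non-zero polynomial in $\Qb[t,Y]$ whose degree and absolute logarithmic projective height are at most $H$.

\begin{lemma}\label{lem:eis}
If $y\ne0$ has complexity at most $H$, there is an adelic constant $E$ such that, for $s>E_v$, the series $y$ converges and
\begin{equation}\label{eq:eis}
\big|\log|y(\tau)|_v-s\log|y|_\LL\big|\le E_v~.
\end{equation}
One can take $|E|\le H^C$ for an absolute constant $C$.
\end{lemma}

\begin{proof}
Write $y=t^{\ord y}\sum_{j\ge0}a_jt^{j/q}$ with $q\le H$. The quantitative Eisenstein theorem \cite[Theorem~6.3]{BB} gives an adelic constant $E'$ with $|E'|\le H^C$ and $\log|a_j|_v\le E'_v(1+j/q)$. The product formula then yields $\sum_v|\log|a_0|_v|\le2|E'|$. When
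\[
s>E'_v+q\big(E'_v+|\log|a_0|_v|+2\varepsilon_v\big)~,
\]
the sum of the terms with $j\ge1$ has absolute value less than $2^{-\varepsilon_v}|a_0|_v$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $S\subset\cA$ be a finite set containing $0$. Suppose that $E_v\ge\varepsilon_v$ and that~\eqref{eq:eis} holds for all non-zero differences of elements of $S$. Let $s>E_v$, and let $z\in\C_v$ be distinct from all the $y(\tau)$. Then there exists $x\in\Pan$ such that
\[
\big|\log|z-y(\tau)|_v-s\log|x-y|\big|\le2E_v\quad\text{for all }y\in S~.
\]
\end{lemma}

\begin{proof}
Choose $y_0\in S$ minimizing $\varrho=|z-y_0(\tau)|_v$. Then $|z-y(\tau)|_v$ is equal to $\max\{\varrho,|y(\tau)-y_0(\tau)|_v\}$ up to a factor $2^{\varepsilon_v}$. We may therefore take $x=\zeta(y_0,\varrho^{1/s})$.
\end{proof}

Consider an expression built by sums, differences and maxima from real constants, from the functions $\log|z-y|$ with $y\in S$, and from terms $\log|a|$ with $a\in\cA^*$ satisfying~\eqref{eq:eis}. By the lemma, its specialization at $z$ is $s$ times its value at $x$, with an error of at most $2E_v$ for each term. Hence any inequality between such expressions that holds on $\Pan$ also holds after specialization, up to this error.

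Apply this to the two expressions of $\psi_F$, namely its definition and~\eqref{eq:model}. We get an adelic constant $c$, with $c_v\ge\varepsilon_v$, such that for $s>c_v$ the map $f_t$ has degree $d$ and
\begin{equation}\label{eq:psi}
\big|\log\|F_t(z,1)\|_v-d\log^+|z|_v-\psi_{F,t}(z)\big|\le c_v,\qquad|\psi_t|\le Cs\quad(\psi\in\cF)~.
\end{equation}
No root of $t$ is needed here, by our assumption on the zeroes and poles of $f$. We shall enlarge $c$ finitely many times.

\subsection{An adelic characteristic function}
Fix $q\ge1$ and an adelic constant $\sigma$. Let $\cM(q,\sigma)$ be the field of series in $K((\tau))$ that extend meromorphically to the disc $\{|\tau|_v^q<e^{-\sigma_v}\}$ at every place $v$. Let $\nu_R$ be the Haar probability measure on the circle $|\tau|=R$ when $v$ is Archimedean, and the Dirac mass at $\zeta(0,R)$ otherwise.

For a non-zero vector or polynomial $Q$ with coefficients in $\cM(q,\sigma)$, put
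\[
T_v(Q)=\lim_{R^q\uparrow e^{-\sigma_v}}\Big(\int\log\|Q\|_v\,d\nu_R-\sum_{0<|\xi|_v<R}\ord_\xi(Q)\log\frac R{|\xi|_v}\Big),\qquad T(Q)=\sum_vT_v(Q)~.
\]
Here $\ord_\xi(Q)$ is the smallest order at $\xi$ of a coefficient, and the value $+\infty$ is allowed. For a function $\varphi\in\cM(q,\sigma)$, we write $T_v(\varphi)$ and $T(\varphi)$ for these quantities with $Q=(1,\varphi)$. They do not change when $q$ is replaced by a multiple.

We call $Q$ \emph{primitive} if $\|Q\|_\LL=1$. In that case the expression in parentheses is non-decreasing in $R$, so $T(Q)$ does not increase when $\sigma$ is enlarged.

If $|\varphi|_\LL=1$, Jensen's formula gives $T_v(\varphi Q)=T_v(Q)+\log|\varphi(0)|_v$. By the product formula,
\begin{equation}\label{eq:fmt}
T(\varphi Q)=T(Q)\quad\text{and}\quad T(1/\varphi)=T(\varphi)\qquad\text{when }|\varphi|_\LL=1~.
\end{equation}
We also have the elementary inequalities
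\begin{gather}
T(\varphi\varphi')\le T(\varphi)+T(\varphi'),\quad T(\varphi+\varphi')\le T(\varphi)+T(\varphi')+\log2,\quad T(t^a)\le|a|\,|\sigma|~,\label{eq:rules}\\
\textstyle\sum_jT(Q_j)\le T\big(\prod_jQ_j\big)+2\sum_j\deg Q_j~.\label{eq:gelfond}
\end{gather}
The last one is for binary forms, and follows from the lemmas of Gauss and Gelfond.

The characteristic controls the values of a function at individual parameters, once these values are truncated.

\begin{lemma}\label{lem:point}
Suppose that $\varphi\in\cM(q,\sigma)$ has no pole at $0$. If $s>2\sigma_v+4\varepsilon_v+\log^+|1/q|_v$, then
\[
\frac1q\sum_{\tau^q=t}\min\{\log^+|\varphi(\tau)|_v,\,s\}\le6\,T_v(\varphi)~.
\]
\end{lemma}

\begin{proof}
Take $\varrho=R^q$ slightly smaller than $e^{-\sigma_v}$. Let $G_R$ be the Green function of the disc of radius $R$; at a finite place it is $G_R(\tau,\xi)=\log(R/|\tau-\xi|)$.

By the Poisson--Jensen formula, $\log^+|\varphi(\tau)|\le h(\tau)+\sum_\xi G_R(\tau,\xi)$, where $\xi$ ranges over the poles with multiplicity. Here $h$ is the Poisson integral of $\log^+|\varphi|$, which at a finite place is the constant $\int\log^+|\varphi|\,d\nu_R$. The average of $h$ over the roots of $\tau^q=t$ is a non-negative harmonic function of $t$. By Harnack's inequality it is at most $2\int\log^+|\varphi|\,d\nu_R$. It thus suffices to prove that for each pole $\xi$, with $t_1=\xi^q$,
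\begin{equation}\label{eq:green}
\sum_{\tau^q=t}\min\{G_R(\tau,\xi),s\}\le6\log(\varrho/|t_1|)~.
\end{equation}
Note that $\sum_{\tau^q=t}G_R(\tau,\xi)=G_\varrho(t,t_1)$.

Assume that $v$ is Archimedean, so that $|t|<e^{-4}\varrho$. For any $t'$ with $|t'|\le\varrho/7$ and $|t'-t_1|\ge|t_1|/2$ we have
\[
G_\varrho(t',t_1)\le3\log(\varrho/|t_1|)~.
\]
This follows from Harnack's inequality if $|t_1|\ge\varrho/2$, and from $G_\varrho(t',t_1)\le\log(4\varrho/|t_1|)$ otherwise. So~\eqref{eq:green} holds unless $t$ lies in the disc $U=\{|t'-t_1|<|t_1|/2\}$.

If $t\in U$, then $s\le2\log(\varrho/|t_1|)$. Let $\tau^*$ be the branch of the $q$-th root on $U$ that sends $t_1$ to $\xi$. It contributes at most $s$ to~\eqref{eq:green}. The sum of $G_R(\tau,\xi)$ over the other roots is harmonic on $U$, and is at most $3\log(\varrho/|t_1|)$ on $\partial U$. We conclude by the maximum principle.

Assume now that $v$ is finite. Then~\eqref{eq:green} is clear if $|t-t_1|\ge|t_1|$. Otherwise $|t|=|t_1|$, so again $s\le2\log(\varrho/|t_1|)$. A root $\tau^*$ closest to $\xi$ contributes at most $s$. The other roots satisfy $|\tau-\xi|\ge|\tau-\tau^*|$, and $\prod_{\tau\ne\tau^*}|\tau-\tau^*|=|q|\,|\tau^*|^{q-1}$. Together they contribute at most $s+\log|1/q|\le2s$.
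\end{proof}

\subsection{The main estimate}
Let $Q$ be a primitive binary form of degree $n$ with coefficients in $\cM(q,\sigma)$, where $\sigma\ge c$. Denote by $p_1,\dots,p_n\in\PP^1(\LL)$ its roots, and by $p_1(\tau),\dots,p_n(\tau)\in\PP^1(\C_v)$ those of its specialization. The latter are defined by continuity at the zeroes and poles of $Q$. For $\psi\in\cF$, $\ell\ge1$ and $s>\sigma_v$, set
\[
\Dev_v(t)=\frac1q\sum_{\tau^q=t}\Big|\sum_{j=1}^n\psi_t\big(f_t^\ell(p_j(\tau))\big)-s\sum_{j=1}^n\psi\big(f^\ell(p_j)\big)\Big|~.
\]

\begin{proposition}\label{prop:main}
If $f$ is bad, then
\[
\sum_v\ \sup_{s>\sigma_v}\Dev_v(t)\le C\,\delta^\ell\,T(Q)+C^\ell\big(1+|\sigma|+\log q\big)~.
\]
Here $\delta<d$, and both $\delta$ and $C$ depend only on $f$ and $n$.
\end{proposition}

\begin{proof}
Let $\Gamma(\tau)$ be the quantity inside the absolute value in $\Dev_v(t)$. Since $\cF=-\cF$, it is enough to estimate its positive part. By~\eqref{eq:psi} we always have $|\Gamma|\le Cs$. Let $u$ be given by Proposition~\ref{prop:majorant} for the roots $p_j$. We write it as in~\eqref{eq:model} and~\eqref{eq:type}, with $R=C\ell$.

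\emph{Step 1: specializing the majorant.}
Write $F^\ell(z,1)=(A,B)$. Let $y$ range over the centers appearing in the expression~\eqref{eq:model} of $\psi$. Then $\psi\circ f^\ell$ is built from $\log|B|$ and the $\log|A-yB|$, and all roots of these polynomials lie in $S_\ell$.

Consider the leading coefficients of these polynomials and the differences of finite points of $S_\ell$. There are at most $C^\ell$ of them. They are obtained by a bounded number of eliminations from polynomials of degree and height $O(d^\ell)$, so they have complexity at most $C^\ell$. This bound is uniform in $b$, because roots of unity have height zero.

Lemmas~\ref{lem:eis} and~\ref{lem:transfer} now give an adelic constant $E$, with $E_v\ge\varepsilon_v$ and $|E|\le C^\ell$, such that
\begin{equation}\label{eq:step1}
\psi_t\circ f_t^\ell\le u_\tau+C^\ell E_v\quad\text{on }\PP^1(\C_v),\text{ for }s>E_v~.
\end{equation}
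The ramification indices of the points of $S_\ell$ divide $q_0(d!)^\ell$ for a fixed $q_0$. From now on we work in $\cM(q',\sigma')$, where $q'=qq_0(d!)^\ell$ and $\sigma'=\sigma+E$. By~\eqref{eq:fmt}, we may assume that one coefficient of $Q$ equals $1$. Each coefficient then has characteristic at most $T(Q)$.

\emph{Step 2: the product formula.}
For each index $i$, expand $Q(y_i+w,1)=\sum_ja_{ij}w^j$ and put
\[
\kappa_i=\min_j\{\ord a_{ij}+j\rho_i\},\qquad\lambda_i(\tau)=\kappa_is+\log\max_j|a_{ij}(\tau)|_v\,|t|_v^{j\rho_i}~.
\]
Here $\ord$ is normalized by $\ord t=1$. We have $|\kappa_i|\le C\ell$ by~\eqref{eq:type}.

The logarithmic Mahler measure of a polynomial of degree at most $n$ is the logarithm of its norm, up to $C\varepsilon_v$. We apply this to $Q(y_i+w,1)$ with radius $|t|_v^{\rho_i}$, and over $\LL$ with radius $e^{-\rho_i}$. The leading coefficients cancel because $\sum m_i=0$, and we obtain
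\begin{equation}\label{eq:step2}
\sum_ju_\tau(p_j(\tau))-s\sum_ju(p_j)\le\sum_im_i\lambda_i(\tau)+C\|u\|\varepsilon_v~.
\end{equation}

Let $\alpha_{ij}$ be the least element of $\frac1{q'}\Z$ that is at least $\kappa_i-j\rho_i$, and put $\varphi_{ij}=t^{-\alpha_{ij}}a_{ij}$. These functions have no pole at $0$. If the minimum defining $\kappa_i$ is attained at $j(i)$, then $|\varphi_{ij(i)}|_\LL=1$ and
\[
\log|\varphi_{ij(i)}(\tau)|_v\le\lambda_i(\tau)\le\max_j\log|\varphi_{ij}(\tau)|_v~.
\]
Let $\Phi_i$ consist of the $\varphi_{ij}$ and of $1/\varphi_{ij(i)}$. Then $|\lambda_i|\le\sum_{\varphi\in\Phi_i}\log^+|\varphi|_v$.

By~\eqref{eq:type} and~\eqref{eq:eis} we have $T(y_i)\le C\ell\,|\sigma'|$. Hence~\eqref{eq:rules} and~\eqref{eq:fmt} give
\begin{equation}\label{eq:step3}
T(\varphi)\le C\,T(Q)+C\ell\,(1+|\sigma'|)\quad\text{for all }\varphi\in\Phi_i~.
\end{equation}

\emph{Step 3: summation.}
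Recall that $u(p_j)=\psi(f^\ell(p_j))$, that $\Gamma\le Cs$, and that $|m_i|\ge1$. Combining~\eqref{eq:step1} and~\eqref{eq:step2}, we get
\[
\Gamma(\tau)\le C\sum_i|m_i|\sum_{\varphi\in\Phi_i}\min\{\log^+|\varphi(\tau)|_v,s\}+C^\ell E_v~.
\]
This holds off the zeroes and poles of $Q$, and hence for all $s>\sigma'_v$ by continuity.

When $s>2\sigma'_v+4\varepsilon_v+\log^+|1/q'|_v$, we average over $\tau$ and apply Lemma~\ref{lem:point}. For smaller $s$ we use $\Gamma\le Cs$. Finally we sum over $v$. The result follows from~\eqref{eq:step3}, from $\sum|m_i|\le C\delta^\ell$, and from $\sum_v\log^+|1/q'|_v=\log q'$.
\end{proof}

\section{Convergence of iterated preimages}\label{sec:radius}

We shall apply Proposition~\ref{prop:main} to forms whose coefficients involve the points of $f^{-N}(b)$, where $b$ is a root of unity. For this we need these series to extend to discs for which $|\sigma|$ is much smaller than $d^N$.

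Throughout this section $N\ge1$, and we exclude finitely many values of $b$. Namely, $b$ must not be the reduction of an exceptional point. Nor may it be the reduction of a point $f^j(p)$ with $j\le N$, where $p$ is critical or $p=\infty$.

\subsection{Bad maps}
We use the following form of the $p$-adic Riemann existence theorem. For each place $v$ there is $\gamma_v\in(0,1]$, depending only on $d$ and on the residue characteristic, with this property. Any finite \'etale covering of degree $d$ of an annulus $\{a\le|\tau|\le a'\}$ over $\C_v$ restricts, over $\{a/\gamma_v\le|\tau|\le\gamma_va'\}$, to a disjoint union of Kummer coverings $\xi\mapsto\xi^j$. This is due to Gabber and L\"utkebohmert, see~\cite{Lu} and \cite[Theorem~2.4.3]{Ra}. One can take $\gamma_v=1$ when $v$ is Archimedean, and also when its residue characteristic exceeds $d$, by \cite[Theorem~6.3.5]{Be}.

\begin{proposition}\label{prop:bad}
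Suppose $f$ is bad. There is an adelic constant $\sigma$ such that
\[
f^{-N}(b)\subset\cM((d!)^N,\sigma)\quad\text{and}\quad|\sigma|\le C\delta_1^N~,
\]
where $C$ and $\delta_1<d$ are independent of $N$ and $b$.
\end{proposition}

\begin{proof}
We first show that the critical orbits avoid $b$ on suitable discs. Let $p$ be a critical point and $1\le j\le N$. Write $j=J+\ell$, with $\ell=\lceil\eta j\rceil$ for a small $\eta>0$.

The image under $F^J$ of a fixed primitive lift of $p$ has order at most $Cd^J$ at $t=0$, and norm at most $\exp(Cd^Jc_v)$ for $s>c_v$. So $f^J(p)$ is the root of a primitive linear form $Q$ over $\cM(1,c)$ with $T(Q)\le Cd^J$.

Apply Proposition~\ref{prop:main} to $Q$ and $\psi_b$. For $\eta$ small enough, the bound it provides is at most $C\delta_2^j$, with $1<\delta_2<d$. By our choice of $b$ we have $\psi_b(f^j(p))=0$. Hence $\Dev_v(t)=s$ at every solution of $f_t^j(p(t))=b$ with $s>c_v$.

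Let $\sigma^0_v$ be the supremum of $c_v$ and of the values of $s$ at these solutions, over all $p$ and all $j\le N$. It vanishes for almost all $v$ by Lemma~\ref{lem:eis}, and we have just shown that $|\sigma^0|\le C\delta_2^N$.

Now let $y_0=b,y_1,\dots,y_N$ satisfy $f(y_{j+1})=y_j$, and let $q_j$ be the ramification index of $y_j$. It divides $(d!)^j$. Suppose that $y_j\in\cM(q_j,\sigma^j)$ with $\sigma^j\ge\sigma^0$. By the choice of $\sigma^0$, the equation $f_t(z)=y_j(\tau)$ defines an \'etale covering of degree $d$ of the punctured disc in the variable $\tau=t^{1/q_j}$.

Multiply the radius of this disc by $\gamma_v$ and extract a root of order $d!$ of $\tau$. The covering becomes trivial over every closed subannulus, hence over the whole punctured disc. Its sections agree near $0$ with the Puiseux solutions. Therefore $y_{j+1}\in\cM(q_{j+1},\sigma^{j+1})$, where
\[
\sigma_v^{j+1}=\sigma_v^j+q_j\log(1/\gamma_v)~.
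\]
The proposition follows from the bound on $q_j$ in Lemma~\ref{lem:split}(2).
\end{proof}

\subsection{Good maps}
For good maps the discs are much larger, but they depend on the preimage.

\begin{proposition}\label{prop:good}
Suppose $f$ is good, and let $y\in f^{-N}(b)$. Then $y\in\Qb[[t]]$. There is an adelic constant $\sigma$ with $|\sigma|\le CN$ such that, for $s>\sigma_v$, the series $y$ converges and $|y(t)|_v\le e^{\sigma_v}$. The constant $C$ is independent of $N$, $b$ and $y$.
\end{proposition}

\begin{proof}
Put $y_j=f^{N-j}(y)$ and let $x_j$ be its reduction. The $x_j$ are finite, and for $j\ge1$ they are not critical for the reduced map. They are iterated preimages of a root of unity under this map, which has degree $d$. Hence their heights are uniformly bounded.

Write $F(z,1)=(A_t(z),B_t(z))$, and substitute $z=x_{j+1}+\xi$ and $w=x_j+\omega$ in $A_t(z)-wB_t(z)=0$. The coefficient of $\xi$ is a non-zero algebraic number of bounded height. Dividing by it, we get an equation $\xi=\Phi(t,\xi,\omega)$. The series $\Phi$ has no constant term and no monomial $\xi$. Its coefficients of degree $i$ are bounded by $e^{i\theta_v}$, for an adelic constant $\theta$ with $|\theta|\le C$.

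By the contraction principle, the solution $\xi(t,\omega)$ is analytic for $\max\{|t|,|\omega|\}<e^{-\theta'_v}$, where $\theta'_v=C(\theta_v+\varepsilon_v)$. In this range it satisfies $|\xi|\le e^{\theta'_v}\max\{|t|,|\omega|\}$. Compose these $N$ solutions, and let $\Theta$ be the sum of the corresponding constants $\theta'$. Then $y$ converges and $|y(t)-x_N|_v<1$ for $s>\Theta_v$. We take $\sigma_v=\Theta_v+\log^+|x_N|_v+\varepsilon_v$.
\end{proof}

\section{Degeneration of Mahler measures}

We now prove the three theorems of the introduction.

Theorem~\ref{thm:local} is unaffected by enlarging $K$, by replacing $t$ with a root, and by changing coordinates in the factors with matrices in $\mathrm{GL}_2(\cA)$. By Lemma~\ref{lem:eis}, it is also unaffected by multiplying $P$ or some $F_i$ by an element of $\cA^*$. Since $\cA$ is dense in $\LL$, we may thus assume that $\|P\|_\LL=1$, and that each $f_i$ is as in \S\ref{sec:setup} and is either good or bad.

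\subsection{Approximation by classical Mahler measures}
In this subsection the ground field is $\LL$, or $\C_v$ with $t$ fixed. For a multihomogeneous polynomial, $\fm$ denotes the logarithmic Mahler measure of its dehomogenization. In the non-Archimedean case this is the logarithm of its norm. We write $Z\wedge W$ for the determinant of two vectors.

Let $N=(N_1,\dots,N_r)$ and $D_N=\prod_id_i^{N_i}$. Factor $F_i^{N_i}(Z)\wedge W_i=\prod_{w_i}Z\wedge w_i$ into $d_i^{N_i}$ linear forms, and set
\[
P_N(W_1,\dots,W_r)=\prod_{w_1,\dots,w_r}P(w_1,\dots,w_r),\qquad g_N=\frac{\fm(P_N)}{D_N}~.
\]
This is an iterated resultant, hence a polynomial in the $W_i$ and in the coefficients of $P$ and of the $F_i$. In one variable, the construction sends $Q=\prod_ja_j\wedge Z$ to $F^N_*Q=\prod_jF^N(a_j)\wedge W$.

The product $\prod_{w_i}\|w_i\|$ is the multiplicative Mahler measure of the form $F_i^{N_i}(Z)\wedge W_i$. Estimating $P_N$ on the unit polydisc, we therefore get
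\begin{equation}\label{eq:size}
\log\|P_N\|_v\le D_N\big(\log\|P\|_v+Cc_v\big)\quad\text{for }s>c_v~.
\end{equation}

Let $N'$ be obtained from $N$ by adding $1$ to $N_i$. Fix $b=(b_j)_{j\ne i}$ and put $W_j=(b_j,1)$. We have $P_N(\cdot,b)=\prod_w(F_i^{N_i})_*P(\cdot,w)$, where $w=(w_j)_{j\ne i}$. If this form is non-zero, then
\begin{equation}\label{eq:incr}
I(b):=\frac{\fm(P_{N'}(\cdot,b))}{D_{N'}}-\frac{\fm(P_N(\cdot,b))}{D_N}=\frac1{D_{N'}}\sum_w\ \sum_{P(p,w)=0}\Psi_i\big(f_i^{N_i}(p)\big)~,
\end{equation}
where $\Psi_i=\log\|F_i(Z)\|-d_i\log\|Z\|$. Over $\LL$ we have $\Psi_i=\psi_{F_i}$. Over $\C_v$, the function $\Psi_i$ is within $c_v$ of $\psi_{F_i,t}$ by~\eqref{eq:psi}.

In the Archimedean case, $g_{N'}-g_N$ is the mean of $I(b)$ over the unit torus. Otherwise it is the value of $I(b)$ for any integral $b$ whose reduction avoids a certain hypersurface. In particular
\begin{equation}\label{eq:trivial}
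|g_{N'}-g_N|\le n_i\,d_i^{-N_i-1}\sup|\Psi_i|~.
\end{equation}
Over $\LL$ this shows that $g_N$ is bounded, so that
\begin{equation}\label{eq:order}
0\le\ord P_N\le CD_N~.
\end{equation}

\begin{lemma}\label{lem:limit}
Let $M$ be the dynamical Mahler measure of $P$. As all $N_i$ tend to infinity, $g_N$ converges to $M+\sum_i\frac{n_i}{d_i(d_i-1)}\log|\Res F_i|$.
\end{lemma}

\begin{proof}
In the definition of $M$, replace $G_i$ by $d_i^{-N_i}\log\|F_i^{N_i}\|$, and replace $\mu_i$ by the corresponding curvature measure $d_i^{-N_i}(f_i^{N_i})^*\nu_1$. Call the result $M_N$. The metrics converge uniformly, so $M_N\to M$ by integration by parts, see~\cite{CLT}.

By the definition of $P_N$ we have $g_N=M_N+\sum_in_i\varkappa_i$, where $\varkappa_i$ depends only on $F_i$ and $N_i$. To find its limit, take $r=1$ and $P=a\wedge Z$. Then $g_N\to G(a)$, and by \cite[\S10.2]{BR},
\[
G(a)=\int\big(\log|a\wedge Z|-G(Z)\big)\,d\mu+\frac{\log|\Res F|}{d(d-1)}~.\qedhere
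\]
\end{proof}

\subsection{Decay of the increments}
Define multi-indices $N^{(k)}$ as follows. Start from $N^{(0)}=0$. At each step, add $1$ to a coordinate $N_i$ for which $d_i^{N_i}$ is smallest, and call this smallest value $X_k$. For $N=N^{(k)}$ and every $j$ we then have
\[
X_k\le d_j^{N_j}\le d_jX_k,\qquad X_{k+r}\ge2X_k~.
\]
Let $\cE_{k,v}(t)$ be the value of $g_{N^{(k)}}$ at $t\in\C_v$, minus $s$ times its value over $\LL$.

\begin{proposition}\label{prop:decay}
There exists $\eta>0$ such that, whenever $X_k\ge2$,
\[
\sum_v\ \sup_{s>c_v}\big|\cE_{k+1,v}(t)-\cE_{k,v}(t)\big|\le CX_k^{-\eta}~.
\]
\end{proposition}

\begin{proof}
Write $N=N^{(k)}$, $N'=N^{(k+1)}$ and $X=X_k=d_i^{N_i}$. If $f_i$ is good, then $\Psi_i=0$ over $\LL$ and $|\Psi_i|\le c_v$ over $\C_v$. In that case~\eqref{eq:trivial} suffices.

Assume that $f_i$ is bad. Write $N_i=J+\ell$, where $\ell\ge1$ will be chosen at the end. Let $N''$ be obtained from $N$ by replacing $N_i$ with $J$.

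\emph{Step 1: reduction to roots of unity.}
Let the $b_j$, for $j\ne i$, be roots of unity of distinct large prime orders. The conjugates of $b$ over the field of definition of the data are then all the tuples with these orders. If the primes are large enough, $b$ avoids any given hypersurface. So we may assume that the results of \S\ref{sec:radius} apply to $f_j$, $N_j$ and $b_j$. We may also assume that substituting $b$ does not change the $t$-adic norms of $P_N$, $P_{N'}$ and $P_{N''}$. In particular the value $I_\LL(b)$ of~\eqref{eq:incr} over $\LL$ is $g_{N'}-g_N$.

Fix $v$ and $t$, and let the primes tend to infinity. The proportion of conjugates of $b$ at which $I_t$ is undefined tends to $0$, and the average of $I_t$ over the others tends to $g_{N'}(t)-g_N(t)$. At an Archimedean place, this holds because the conjugates equidistribute on the torus, and $I_t$ is bounded and continuous off a closed null set. At a finite place, it holds because a vanishing proportion of them reduce into any given hypersurface.

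It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\sum_v\ \sup_{s>c_v}\big|I_t(b)-sI_\LL(b)\big|\le CX^{-\eta}
\end{equation}
uniformly in $b$. Here $v$ ranges over the places of a field containing $b$, and $t$ over the parameters at which $I_t(b)$ is defined. Indeed, we may then fix finitely many places and one parameter at each of them, and pass to the limit.

\emph{Step 2: the forms attached to the branches.}
Let $y=(y_j)_{j\ne i}$ range over the $D_N/X$ tuples with $y_j\in f_j^{-N_j}(b_j)$. Let $\sigma(y)$ be the maximum of $c$ and of the adelic constants given by Propositions~\ref{prop:bad} and~\ref{prop:good}. Put $q=\prod_j(d_j!)^{N_j}$. Since $d_j^{N_j}\le CX$ for all $j$, there is $\eta_1>0$ such that
\begin{equation}\label{eq:sigma}
1+|\sigma(y)|+\log q\le CX^{1-\eta_1}~.
\end{equation}
Substitute $Z_j=(y_j,1)$ in $P$ for $j\ne i$, apply $(F_i^J)_*$, and divide by a suitable power of $t$. This gives a primitive binary form $Q_y$ of degree $n_i$ with coefficients in $\cM(q,\sigma(y))$. We claim that
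\begin{equation}\label{eq:sumT}
\sum_yT(Q_y)\le CD_{N''}\log X~.
\end{equation}

To see this, group the tuples $y$ according to their components in the good factors. Let $D^*$ be the number of groups. On each group $\sigma(y)$ is constant. Let $\sigma^*$ be the maximum of $c$ and of the constants given by Proposition~\ref{prop:good} for the good components. Then $\sigma^*\le\sigma(y)$ and $|\sigma^*|\le C\log X$.

The product of the $Q_y$ over a group is proportional to the following form $\Pi$. Substitute the good components $(y_j,1)$ in $P$, perform the construction of $P_{N''}$ in the remaining variables, and set $W_j=(b_j,1)$ for the bad indices $j\ne i$. The coefficients of $\Pi$ lie in $K[[t]]$. As in~\eqref{eq:size}, they converge for $s>\sigma^*_v$ and are bounded there by $\exp(C\sigma^*_vD_{N''}/D^*)$. Hence, with $a=\ord\Pi$,
\[
T(t^{-a}\Pi)\le(CD_{N''}/D^*+a)\,|\sigma^*|~.
\]
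By~\eqref{eq:fmt} and~\eqref{eq:gelfond}, a bound of the same shape holds for the sum of the $T(Q_y)$ over the group.

For good $j$, the leading coefficient of $F_j^{N_j}(z,1)\wedge(b_j,1)$ is a $t$-adic unit. So the product of the forms $\Pi$ over all groups is $P_{N''}(\cdot,b)$ up to a unit. By~\eqref{eq:order}, the orders $a$ add up to at most $CD_{N''}$. This proves~\eqref{eq:sumT}.

\emph{Step 3: conclusion.}
Fix $v$, a parameter $t$ with $s>c_v$, and a root $\tau$ of $\tau^q=t$. The tuples $y$ with $\sigma_v(y)<s$ can be specialized at $\tau$. They account for equally many of the tuples of preimages of $b$ at the parameter $t$, counted with multiplicity. For a bad factor, this is because all the branches specialize together. For a good factor, the product of the $z-y_j$ over the convergent branches divides $F_j^{N_j}(z,1)\wedge(b_j,1)$.

Each remaining tuple, over $\LL$ or over $\C_v$, contributes at most $Cs$ to $D_{N'}|I_t(b)-sI_\LL(b)|$. Moreover $s\le\sigma_v(y)$ for the remaining tuples $y$. Averaging over $\tau$, and using~\eqref{eq:psi} and~\eqref{eq:incr}, we obtain
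\[
D_{N'}\big|I_t(b)-sI_\LL(b)\big|\le\sum_{y:\,\sigma_v(y)<s}\Dev^y_v(t)+C\sum_y\sigma_v(y)~.
\]
Here $\Dev^y_v$ is attached to $Q_y$, $\psi_{F_i}$ and $\ell$.

Now apply Proposition~\ref{prop:main}, together with~\eqref{eq:sigma} and~\eqref{eq:sumT}. The left-hand side of~\eqref{eq:goal} is at most
\[
C(\delta/d_i)^\ell\log X+C^\ell X^{-\eta_1}~.
\]
Taking $\ell=\lceil\eta_2N_i\rceil$ with $\eta_2>0$ small enough proves~\eqref{eq:goal}.
\end{proof}

\subsection{The asymptotic expansion}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\cE_v=\lim_k\cE_{k,v}$. By Lemma~\ref{lem:limit}, the function $M_v-M_{\NA}s$ differs from $\cE_v$ by a linear combination of the functions $\log|\Res F_{i,t}|_v-s\log|\Res F_i|_\LL$. These are bounded by an adelic constant, and each of them is a constant plus $O(|t|_v)$. It is thus enough to study $\cE_v$.

Fix $k_0$ with $X_{k_0}\ge2$. After enlarging $c$, Lemma~\ref{lem:eis} shows that $|\cE_{k_0,v}|$ is bounded by an adelic constant for $s>c_v$. Summing Proposition~\ref{prop:decay} over $k\ge k_0$ proves~\eqref{eq:A2}.

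Now fix $v$, and allow $C$ to depend on it. For $k\ge k_0$ we have
\begin{equation}\label{eq:tail}
\sup_{s>c_v}|\cE_v-\cE_{k,v}|\le CX_k^{-\eta}~.
\end{equation}
Put $N=N^{(k)}$, $D=D_N$ and $A_t=t^{-\ord P_N}P_N$, so that $\cE_{k,v}(t)=\fm(A_t)/D$. This function is continuous at $t=0$. By~\eqref{eq:tail}, so is $\cE_v$, and~\eqref{eq:tail} also holds at $t=0$.

By~\eqref{eq:size}, \eqref{eq:order} and the maximum principle, we have $\log\|A_t\|_{v'}\le CDc_{v'}$ on the disc $|t|_{v'}<e^{-c_{v'}}$, at every place $v'$. The product formula and the Schwarz lemma then give
\[
\|A_0\|_v\ge e^{-CD},\qquad\|A_t-A_0\|_v\le e^{CD-s}~.
\]
Given a large $s$, choose $k$ so that $D$ is comparable to $\sqrt s$. If $v$ is finite, it follows that $\cE_{k,v}(t)=\cE_{k,v}(0)$.

Suppose that $v$ is Archimedean. A non-zero polynomial $A$ of degree at most $n$ in each of $r$ variables satisfies
\[
\int|A|^{-1/2n}\,d\nu_1^{\otimes r}\le C^r\|A\|^{-1/2n}~.
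\]
For $r=1$, this follows from H\"older's inequality applied to the linear factors, and from $\|A\|\le2^ne^{\fm(A)}$. The general case follows by integrating one variable at a time. Since $\log(1+x)\le2n\,x^{1/2n}$, we get
\[
\fm(A')-\fm(A)\le2nC^r\Big(\frac{(n+1)^r\,\|A'-A\|}{\|A\|}\Big)^{1/2n}
\]
for any other such polynomial $A'$. We apply this to $A_0$ and $A_t$ in both orders, with $n$ a fixed multiple of $D$. This gives $|\cE_{k,v}(t)-\cE_{k,v}(0)|\le Ce^{-\sqrt s/C}$.

In both cases $X_k$ is comparable to $s^{1/2r}$. So~\eqref{eq:tail} yields~\eqref{eq:A1} with $\epsilon=\eta/2r$.
\end{proof}

\subsection{Lyapunov exponents}

\begin{proof}[Proof of Theorem~\ref{thm:lyap}]
Since the equilibrium measure is invariant, the Lyapunov exponent can be computed in any continuous metric. In the metric induced by $G$, the logarithm of the norm of the derivative is $\log|\det DF(Z)|-(2d-2)G(Z)-\log|d|$. Thus $\Lyap+\log|d|$ is the dynamical Mahler measure of $\det DF$, both over $\C$ and over $\LL$. The expansion follows from Theorem~\ref{thm:local}.

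Now let $f_t=tz^d+z^{d-1}+2$ with $t>0$ small, and let $G_t=\lim d^{-n}\log^+|f_t^n|$. By the Manning--Przytycki formula,
\[
\Lyap(f_t)=\log d+(d-2)\,G_t(0)+G_t(p),\qquad p=-\frac{d-1}{dt}~.
\]
For $|tz|\ge4$ we have $G_t(z)=\log|z|-\frac s{d-1}+O(|tz|^{-1})$. Applying this to $f_t(p)=p^{d-1}/d+2$, we see that $G_t(p)$ is an affine function of $s$ plus $O(t)$.

It remains to estimate $G_t(0)$. Put $z_n=f_t^n(0)$. For $z\ge1$ we have
\[
\log z-\frac s{d-1}\le G_t(z)\le\log z+C~.
\]
Moreover $z^{d-1}\le f_t(z)\le4z^{d-1}$ for $1\le z\le1/t$. Let $n$ be the first index with $z_n>1/t$. Then $(d-1)^n$, $\log z_n$ and $G_t(z_n)$ are all comparable to $s$. Hence $G_t(0)=d^{-n}G_t(z_n)$ is comparable to $s^{-\kappa_d}$.
\end{proof}

\subsection{Heights of subvarieties}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
Put $r=\dim Y+1$. The canonical adelic line bundle of a rational map of $\PP^1$ has self-intersection zero. By the projection formula, every intersection number containing a factor $\bar L_i^2$ therefore vanishes. Hence
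\[
\hat h_f(Y)=r!\sum_{\#I=r}\Big(\prod_{i\in I}\bar L_i\Big)\cdot(\pi_I)_*Y~,
\]
where $\pi_I$ is the projection onto the factors indexed by $I$. Each cycle $(\pi_I)_*Y$ is the divisor of a multihomogeneous polynomial, and its formation commutes with specialization at all but finitely many points of $B$.

It thus suffices to treat a single term $\bar L_1\cdots\bar L_r\cdot\operatorname{div}(P)$. By the Mahler formula of~\cite{CLT}, and again because $\bar L_i^2=0$, this term is the sum over all places of the dynamical Mahler measures of $P$. This holds over number fields and over $\Qb(B)$.

Choose lifts $F_i$ over $\Qb(B)$. Let $\Sigma\subset B$ be a finite set containing the zeroes and poles of the resultants $\Res F_i$, and of all non-zero coefficients of $P$ and of the $F_i$. Let $K$ be a number field over which these data and the points of $\Sigma$ are defined.

At each $o\in\Sigma$, expand the data in a uniformizer $t\in K(B)$, and let $\alpha_o$ be the resulting number $M_{\NA}$. Put $\mathsf D=\sum_o\alpha_o[o]$. The analogous numbers vanish at points outside $\Sigma$, so $\deg\mathsf D$ is the height over the function field.

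Let $(\lambda_v)$ be a Weil function for $\mathsf D$. At each $o\in\Sigma$ consider the discs $\{|t|_v<e^{-c_v}\}$ given by Theorem~\ref{thm:local}, with $c$ large enough. On these discs, $\lambda_v-\alpha_os$ is bounded by an adelic constant.

Outside these discs, $\lambda_v$ and the logarithms of the absolute values of all the above functions are bounded by an adelic constant. This is Weil's decomposition theorem, see \cite[Proposition~2.1]{DM}. The same is then true of $\fm(P)$ and of the $\Psi_i$, and hence of $M_v$, by~\eqref{eq:trivial} and Lemma~\ref{lem:limit}.

Together with~\eqref{eq:A2}, this gives
\[
\sum_v\ \sup_{B(\C_v)\setminus\Sigma}|M_v-\lambda_v|<\infty~.
\]
Averaging over the conjugates of $x\in B(\Qb)$ and summing over $v$ completes the proof.
\end{proof}

\section{Questions}\label{sec:questions}

\subsection{General endomorphisms of projective spaces}
Our proof handles each factor in one of two ways. A good factor contributes increments that are summable for trivial reasons, and a bad factor satisfies Proposition~\ref{prop:majorant}. For a general endomorphism of $\PP^k$, both behaviours may occur at one point in different directions, and we do not know how to separate them.

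\begin{qst}
Does the expansion of Theorem~\ref{thm:lyap} hold for every algebraic family of endomorphisms of $\PP^k$ defined over a number field?
\end{qst}

\subsection{The exponent}
The exponent $\epsilon$ produced by the proof depends on the family, in particular through the integer $k$ of Lemma~\ref{lem:split}.

\begin{qst}
For $d\ge3$, can one take any $\epsilon<\kappa_d$ in Theorem~\ref{thm:lyap}?
\end{qst}

\subsection{Rationality}
When $Y$ is a point, the divisor $\mathsf D$ has rational coefficients under the Fatou hypothesis of~\cite{DM}. The following question contains the one raised for Lyapunov exponents in \cite[Question~1.2]{LiLuo}; see also~\cite{DG}.

\begin{qst}
In Theorem~\ref{thm:local}, is $M_{\NA}$ always rational when $r=1$?
\end{qst}

\end{document}
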